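\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\nn}{\mathfrak n}
\newcommand{\sC}{\mathsf C}
\newcommand{\sH}{\mathsf H}
\newcommand{\sK}{\mathsf K}
\newcommand{\sT}{\mathsf T}
\newcommand{\sfs}{\mathsf s}
\newcommand{\sfb}{\mathsf b}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\Wick}[1]{[\![#1]\!]}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{The Phase Transition of the Two-Dimensional Abelian--Higgs Model at $\theta=\pi$}
\author{Claude}
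\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the two-dimensional Abelian--Higgs model with vacuum angle $\theta=\pi$ has a phase transition in the scalar mass, for every charge and quartic coupling. For large positive mass squared, charge conjugation is spontaneously broken, and the periodic state is a mixture of exactly two vacua, each with a mass gap. For large negative mass squared and every $\theta$, the periodic state is a single vacuum, whose gap is asymptotically at least the smaller of the classical Higgs and photon masses. The estimates are uniform in the lattice spacing and pass to the continuum limit. We compute the partition function of one fixed torus up to a factor $1+o(1)$, and reach infinite volume by a doubling argument that also tracks the partition function twisted by charge conjugation.
\end{abstract}

\maketitle
\tableofcontents

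\section{Introduction}

The two-dimensional Abelian--Higgs model with vacuum angle $\theta\in[0,2\pi)$ gives a $U(1)$ connection $A$ and a complex scalar field $\phi$ the formal weight
\begin{equation}\label{eq:formal}
\exp\Bigl(-\int\Bigl(\frac{|dA|^2}{2g^2}+|D_A\phi|^2+\sigma|\phi|^2+\lambda|\phi|^4\Bigr)+\frac{i\theta}{2\pi}\int dA\Bigr).
\end{equation}
Here $g>0$ is the charge, $\lambda>0$ is the quartic coupling and $\sigma\in\mathbb R$ is the mass squared. The angle acts as a background electric field. A heavy scalar is expected to leave this field unscreened, so that at $\theta=\pi$ its two signs give two degenerate vacua. In the Higgs regime the field should be screened, and the vacuum should be unique and massive. A phase transition must then separate the two regimes; see \cite{Col76,CDG77,KSTZ19}. We prove this picture.

The weight \eqref{eq:formal} is complex, but it becomes positive in terms of the electric field. Let $\eps\in2^{-\mathbb N}$, $\Lambda=\eps\mathbb Z^2/(L\mathbb Z\times T\mathbb Z)$ and $V=LT$. The second coordinate is time, and integrals over $\Lambda$ are sums multiplied by $\eps^2$. Put
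\[
D_{A,\nu}\phi(x)=\eps^{-1}\bigl(e^{i\eps A_\nu(x)}\phi(x+\eps e_\nu)-\phi(x)\bigr),\qquad
\mathcal V(s)=\lambda s^2+\bigl(\sigma-(4\lambda+g^2)c_1\bigr)s,
\]
where $c_M=(M^2-\Delta)^{-1}(0,0)$ on $\eps\mathbb Z^2$. Thus $\mathcal V(|\phi|^2)$ contains the usual mass counterterms. With $t=\theta/2\pi$, a plaquette angle $\varphi$ receives the Villain weight
\begin{equation}\label{eq:villain}
\sum_{n\in\mathbb Z}\exp\Bigl(-\frac{(\varphi+2\pi n)^2}{2g^2\eps^2}+it(\varphi+2\pi n)\Bigr)
\ \propto\ \sum_{h\in\mathbb Z}\exp\Bigl(-\frac{g^2\eps^2}{2}(h-t)^2+ih\varphi\Bigr).
\end{equation}
Integrating out the links and the phase of $\phi$ leaves a probability measure for $r=|\phi|$ on the sites and integer heights $h$ on the plaquettes:
\begin{equation}\label{eq:measure}
\mu_{L,T}(dr,h)=\frac{e^{-\frac{g^2}2\|h-t\|^2}}{Z(L,T)}\prod_{xy}I_{h_p-h_q}(2r_xr_y)\prod_x e^{-4r_x^2-\eps^2\mathcal V(r_x^2)}\,2\eps^2r_x\,dr_x .
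\end{equation}
Here $p,q$ are the two plaquettes bordering the edge $xy$, and $I_n$ is the modified Bessel function. The electric field and the Higgs density are $E=g(h-t)$ and $\varrho=r^2-c_1$, extended as piecewise constant functions. At $\theta=\pi$, charge conjugation $\sC\colon h\mapsto1-h$ preserves \eqref{eq:measure} and reverses $E$. Fix a smooth $f_0\ge0$, even in each coordinate, supported in $(-\frac12,\frac12)^2$ and with integral one. Our order parameter $\cO$ is $2E(f_0)/g$, truncated to $[-1,1]$.

We call a probability measure $\mu$ a \emph{vacuum with gap $\gamma$} if it is reflection positive in time, is invariant under translations by $2\eps\mathbb Z^2$ (by $\mathbb R^2$ in the continuum), and satisfies
\begin{equation}\label{eq:gap}
|\mu(FF')-\mu(F)\mu(F')|\le6\|F\|_\infty\|F'\|_\infty e^{-\gamma\tau}
\end{equation}
for all bounded local $F,F'$ supported in time slabs at distance $\tau$. The Osterwalder--Schrader Hamiltonian of such a measure has a simple ground state and no spectrum in $(0,\gamma)$.

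\begin{theorem}\label{thm:main}
Fix $g,\lambda>0$. In each of the following cases, for all $\eps\le\eps_0(\sigma)$, the measures $\mu_{2^j,2^j}$ converge locally as $j\to\infty$ to a measure $\mu^\eps$.
\begin{enumerate}
\item[(i)] For every $\delta\in(0,1)$ there is $\sigma_-<0$ such that, for $\sigma\le\sigma_-$ and all $\theta$, the measure $\mu^\eps$ is a vacuum with gap
$(1-\delta)\min\{\sqrt{2|\sigma|},\,g\sqrt{|\sigma|/\lambda}\}$.
\item[(ii)] Let $\theta=\pi$. For every $\gamma>0$ there is $\sigma_+$ such that, for $\sigma\ge\sigma_+$,
\[
\mu^\eps=\tfrac12(\mu^{\eps,+}+\mu^{\eps,-}),
\]
where $\mu^{\eps,\pm}$ are vacua with gap $\gamma$, are exchanged by $\sC$, and satisfy $\pm\mu^{\eps,\pm}(\cO)\ge\frac12$.
\item[(iii)] Let $\theta\ne\pi$. For every $\gamma>0$ there is $\sigma_+(\theta)$ such that, for $\sigma\ge\sigma_+(\theta)$, the measure $\mu^\eps$ is a vacuum with gap $\gamma$.
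\end{enumerate}
The thresholds $\sigma_\pm$ do not depend on $\eps$.
\end{theorem}

At $\theta=\pi$, the correlation of $\cO$ with its time translates therefore decays exponentially for $\sigma\le\sigma_-$, and tends to a positive limit for $\sigma\ge\sigma_+$.

\subsection{Continuum limit}

Both phases survive the removal of the lattice.

\begin{theorem}\label{thm:cont}
In each case of Theorem~\ref{thm:main}, the laws of $(E,\varrho)$ under $\mu^\eps$ or $\mu^{\eps,\pm}$ are tight in $H^{-2}_{\rm loc}(\mathbb R^2)^2$ as $\eps\to0$. Every limit point of the vacua is a vacuum with the same gap. In case \textup{(ii)} the two limits are distinct and are exchanged by $E\mapsto-E$.

In case \textup{(i)}, as $\sigma\to-\infty$, the field $|\sigma|^{-1/2}E(|\sigma|^{-1/2}\,\cdot)$ under any such limit converges in finite-dimensional distributions to the centered Gaussian field with covariance $m^2(m^2-\Delta)^{-1}$, where $m^2=g^2/\lambda$.
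\end{theorem}

The last statement identifies the massive photon of the Higgs mechanism.

\subsection{Main difficulties and proof strategy}

\textbf{Estimates on a fixed torus.} We determine $Z(L,T)$ up to a factor $1+o(1)$ and an extensive term, uniformly in $\eps$. The obstacle is that free fields in different gauge backgrounds become mutually singular as $\eps\to0$. We instead couple them through one white noise and compare their covariances in the Schatten class of order three. The gauge field is then removed one frequency scale at a time (Sections~\ref{sec:higgs} and~\ref{sec:gauge}).

In the Higgs regime, Laplace's method applies to what remains. The zero modes of the Higgs field, the connection and the electric field combine exactly into the partition function of two massive free fields. For a heavy scalar, an $L^2$ argument in the positive representation \eqref{eq:measure} reduces the model to pure gauge theory (Section~\ref{sec:asym}).

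\textbf{Passage to infinite volume.} We use no cluster expansion. The ratio $Z(L,T)^2/Z(L,2T)$ counts the low-lying states on a circle of length $L$. If it is close to one, its distance from one is squared when both sides are doubled. If it is close to two, doubling the time also doubles the splitting of the two levels. We control this instability with the $\sC$-twisted partition function, which is squared when the circle is doubled (Section~\ref{sec:double}).

\subsection{Relation to earlier work}

Brydges, Fr\"ohlich and Seiler constructed the continuum model and verified the Osterwalder--Schrader axioms other than clustering \cite{BFS79a,BFS80,BFS81}; see also King \cite{Kin86}. They also studied $\theta$-vacua on the lattice, including the special value $\theta=\pi$ \cite{BFS79b,Sei82}. A mass gap at fixed lattice spacing was proved in \cite{BBIJ84}. Gaussian scaling limits of lattice Higgs models appear in \cite{Cha24,RYZ26}.

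The recent probabilistic constructions \cite{CC24,BC24,BCCKM26} concern the torus, and \cite{BCCKM26} includes a semiclassical large deviation principle. Our starting point is the work of He \cite{He26}, who proved tightness of the Coulomb gauge measures in the joint continuum and infinite-volume limit. Those measures correspond to the zero-flux sector $Z^0$ in \eqref{eq:Z0}.

The representation \eqref{eq:measure} is well known in physics \cite{Aff91,GGS18}, and \cite{GGS18} observes the transition numerically. We know of no earlier proof of the symmetry breaking or of the transition that is uniform in the lattice spacing.

Several tools are borrowed. Section~\ref{sec:higgs} adapts Nelson's argument \cite{Nel66}. Section~\ref{sec:gauge} is a version of the stability expansion of \cite{BFS81}. The doubling criterion for one vacuum is due to OpenAI \cite[Section~2]{OAI26a}, \cite{OAI26b}; extensions to near degeneracy are discussed by Grover \cite{Gro26}. Reflection positivity for twisted partition functions is used as in \cite{TY85}. We prove every form of these tools that we need.

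\subsection{Discussion and future directions}

We prove nothing about intermediate masses. In particular, we do not determine the order of the transition, for which the simulations of \cite{GGS18} indicate Ising behavior at the couplings studied there. The threshold in Theorem~\ref{thm:main}(iii) is not shown to be uniform as $\theta\to\pi$. Our statements concern limits of periodic measures, rather than all Gibbs states. The continuum limits are subsequential, and we do not prove their rotation invariance.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}

In Sections~\ref{sec:prelim}--\ref{sec:asym}, $L,T\in\eps\mathbb N$, $1\le L,T\le\bar L$ and $g,\lambda\le\bar L$. The constants $c,C$ and those implied by $\lesssim$ depend on $\bar L$, but not on $\eps$ or on any mass. We write $X\doteq Y$ if $X=e^{\mathsf cV}Y$ for some $\mathsf c$ independent of $L$ and $T$.

The symbol $\|\cdot\|$ denotes the $L^2(\Lambda)$ norm or the operator norm, and $\|\cdot\|_{(p)}$ denotes a Schatten norm. The spatial mean of $f$ is $\bar f$. We expand $f=\sum_p\hat f(p)e^{ip\cdot x}$, placing one-forms at edge midpoints. The symbol of $-\Delta$ is $\omega(p)\asymp|p|^2$. We write $\int_{\rm B}$ for $(2\pi)^{-2}\int_{[-\pi/\eps,\pi/\eps]^2}dp$.

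For $1\le M\lesssim1/\eps$ let $G=(M^2-\Delta)^{-1}$, so that $\|G^{1/2}\|_{(3)}\lesssim M^{-1/3}$. Replacing $V^{-1}\sum_p$ by $\int_{\rm B}$ costs at most a constant times the integral of the local supremum of the gradient. We call this the \emph{Riemann sum estimate}. For example, it gives $G(x,x)=c_M+O(1/M)$.

\subsection{Gaussian estimates}

We use three standard facts. If $P$ is a Hilbert-valued polynomial of degree at most $n$ in Gaussian variables, hypercontractivity \cite[Chapters~5--6]{Jan97} gives
\begin{equation}\label{eq:hyper}
\PP(|P|>y\|P\|_{L^2})\le C\exp(-cy^{2/n}).
\end{equation}
If a centered Gaussian field $X$ has frequencies $\lesssim2^j$ and pointwise variance at most $v$, Bernstein's inequality and Gaussian moments give
\begin{equation}\label{eq:sup}
\PP(\|X\|_\infty>y)\lesssim4^je^{-cy^2/v}.
\end{equation}
Finally, $\|fG^{1/2}\|_{(3)}\lesssim\|f\|_{L^3}$ by the Kato--Seiler--Simon inequality \cite[Theorem~4.1]{Sim05}, whose interpolation proof applies on $\Lambda$.

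\begin{lemma}\label{lem:free}
Let $m\ge m_0>0$, $\eps m\le1$, $L\ge1$, $T\ge2$ and $Z_m(L,T)=\det(m^2-\Delta)^{-1/2}$. With a constant depending only on $m_0$,
\[
0\le\log\frac{Z_m(L,T)^2}{Z_m(L,2T)}\le C(m_0)\,L\,e^{-(T-1)(1-\eps m/2)m}.
\]
\end{lemma}
\begin{proof}
Define $\Omega(p_1)>0$ by $4\sinh^2(\eps\Omega/2)=\eps^2(m^2+\omega(p_1,0))$. Taking the product over $p_2$ gives $Z_m\doteq\prod_{p_1}(2\sinh(T\Omega/2))^{-1}$. The logarithm is therefore $\sum_{p_1}\log\coth(T\Omega/2)$. Now use $\Omega\ge(1-\eps m/2)m$ and $\Omega\ge c|p_1|$.
\end{proof}

\section{The lattice model and its transfer operator}

\subsection{Currents}

Let $d\phi=\prod_x\eps^2d^2\phi_x/\pi$. Expanding each edge factor in a Fourier series gives
\begin{equation}\label{eq:currents}
\int e^{-\|D_A\phi\|^2-\int\mathcal V(|\phi|^2)}d\phi=\sum_JW(J)e^{iJ(A)},\qquad W(J)\ge0 .
\end{equation}
Here $J$ runs over divergence-free integer currents, and $J(A)=\eps\sum_{x,\nu}J_\nu(x)A_\nu(x)$. The same holds for any potential depending only on $x$ and $|\phi(x)|$. In particular, the integral is largest at $A=0$. This is the \emph{diamagnetic inequality} \cite{BFS79b}.

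A current with zero winding numbers is the rotated gradient of a height function $h$, which is unique up to an integer constant. For such a current, $J(A)=\langle h,dA\rangle$.

Let $A=a+A^\perp$, where $a$ is uniform on $[-\frac\pi L,\frac\pi L)\times[-\frac\pi T,\frac\pi T)$. The field $A^\perp$ is independent of $a$, Gaussian, divergence-free and of spatial mean zero, with $\E|\hat A^\perp(p)|^2=g^2/(V\omega(p))$. Averaging over $a$ selects zero winding. Hence, summing over heights modulo constants,
\begin{align}
Z^0&:=\E\int e^{-\|D_A\phi\|^2-\int\mathcal V(|\phi|^2)}d\phi=\sum_{[h]}We^{-\frac{g^2}2\|h-\bar h\|^2},\label{eq:Z0}\\
Z&=\sum_{[h]}We^{-\frac{g^2}2\|h-\bar h\|^2}\,\Theta_V(\bar h-t),\label{eq:Z}
\end{align}
where, by Poisson summation,
\begin{equation}\label{eq:theta}
\Theta_V(y)=\sum_{n\in\mathbb Z}e^{-g^2V(n+y)^2/2}=\sqrt{\frac{2\pi}{g^2V}}\sum_{n\in\mathbb Z}e^{-2\pi^2n^2/(g^2V)+2\pi iny}.
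\end{equation}

\subsection{Transfer operator}\label{sub:transfer}

A state consists of the radii on a row of sites and the heights on a row of plaquettes. Write $x'=x+\eps e_1$. Let $\sT_1$ act on the heights, and $\sT_2$ on the radii, with the respective kernels
\[
\prod_xe^{-r_x^2-r_{x'}^2-\eps^2\mathcal V(r_x^2)}I_{h_x-\tilde h_x}(2r_xr_{x'}),\qquad
\prod_xe^{-\frac{g^2\eps^2}{2}(h_x-t)^2}e^{-r_{x'}^2-\tilde r_{x'}^2}I_{h_{x'}-h_x}(2r_{x'}\tilde r_{x'}).
\]
The matrix $(I_{n-n'}(2u))$ is the exponential of $u$ times the adjacency matrix of $\mathbb Z$. So $\sT_1$ is bounded and positive semidefinite, and $\sT_1^{1/2}$ has a nonnegative kernel. The kernel $e^{-r^2-\tilde r^2}I_n(2r\tilde r)$ is a Gaussian convolution on $\mathbb C$ restricted to angular momentum $n$. So $\sT_2$ is also bounded and positive semidefinite. Put $e^{-\eps\sH_L}=\sT_1^{1/2}\sT_2\sT_1^{1/2}$. Then
\begin{equation}\label{eq:trace}
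Z(L,T)=\tr e^{-T\sH_L}=Z(T,L),
\end{equation}
and $\mu_{L,T}$ is reflection positive across rows of sites.

A bounded function $F$ of the variables in a time slab of width $\tau$ is inserted through an operator $\hat F$. Its kernel is bounded in modulus by $\|F\|_\infty$ times that of $e^{-\tau\sH_L}$. Thus $\|\hat F\|\le\|F\|_\infty\|e^{-\tau\sH_L}\|$.

At $\theta=\pi$, $\sC$ commutes with $\sH_L$. The trace $Z_\sC(L,T)=\tr(\sC e^{-T\sH_L})$ is obtained by replacing $I_{h_p-h_q}$ with $I_{h_p+h_q-1}$ along one row of edges. If we transfer in the spatial direction instead, this changes only one Bessel index in $\sT_2$, which remains positive semidefinite. Therefore
\begin{equation}\label{eq:twist}
0\le Z_\sC(2L,T)\le Z_\sC(L,T)^2 .
\end{equation}

\section{Estimates of the Higgs field}\label{sec:higgs}

Colons denote Wick ordering with the constant $c_M$:
\[
\wick{|\phi|^2}=|\phi|^2-c_M,\qquad\wick{|\phi|^4}=|\phi|^4-4c_M|\phi|^2+2c_M^2 .
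\]
Let $\xi$ be complex white noise. We consider fields
\[
\psi=G^{1/2}S\xi,\qquad\|S\|+\|SS^*-1\|_{(3)}\lesssim1,\qquad d(x)=\E|\psi(x)|^2-c_M .
\]
For a second such field $\psi'$, built from the same $\xi$, put $\dist(S,S')=\|S-S'\|+\|SS^*-S'S'^*\|_{(3)}$.

Let $\Wick{\cdot}$ denote Wick ordering with respect to the true law of $\psi$. For $z\ge0$ and a real function $w$, reordering gives
\begin{equation}\label{eq:U}
U:=\lambda\int\wick{(|z+\psi|^2-w)^2}
=\lambda\int\Bigl(\Wick{(z^2-w+2d+2z\re\psi+|\psi|^2)^2}-2d^2+2wd\Bigr).
\end{equation}

\begin{lemma}\label{lem:nelson}
The following estimates hold.
\begin{enumerate}
\item[(i)] $\|d\|\lesssim\|SS^*-1\|_{(3)}+1/M$ and $\|d-d'\|\lesssim\dist(S,S')$.
\item[(ii)] If $Q$ is a monomial in $\psi$ and its conjugate of degree between one and four, then
\[
\Bigl\|\int f\Wick{Q(\psi)}\Bigr\|_{L^2}\lesssim M^{-1/2}\|f\|,\qquad
\Bigl\|\int f\bigl(\Wick{Q(\psi)}-\Wick{Q(\psi')}\bigr)\Bigr\|_{L^2}\lesssim\|S-S'\|\,\|f\| .
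\]
\item[(iii)] Put $\Gamma_0=1+\lambda\|w\|_\infty$ and $\Gamma=1+\Gamma_0+\lambda z^2+\lambda(1+z)\|z^2-w\|_\infty$. Then $\log\E e^{-nU}\lesssim\Gamma_0\log^2\Gamma$ for $1\le n\le4$.
\end{enumerate}
\end{lemma}
\begin{proof}
For any operator $K$, H\"older's inequality and the Kato--Seiler--Simon inequality give
\[
|\tr(fG^{1/2}KG^{1/2})|\le\bigl\||f|^{1/2}G^{1/2}\bigr\|_{(3)}^2\|K\|_{(3)}\lesssim\|f\|_{L^{3/2}}\|K\|_{(3)} .
\]
Part (i) follows by duality.

Let $Q$ have degree $n$. The Wiener chaos kernel of $\int f\Wick{Q(\psi)}$ is obtained from its kernel at $S=1$ by applying an $n$-fold tensor product of $S^*$ and its conjugate. At $S=1$, the squared norm is at most $C\|f\|^2\int G(0,x)^ndx\lesssim\|f\|^2/M$. This proves (ii).

For $\kappa\ge2$, let $\psi_\kappa$ be the part of $\psi$ with $|p|\le\kappa$. Let $U_\kappa$ be the right-hand side of \eqref{eq:U} with $\psi$ replaced by $\psi_\kappa$ and with the same $d$. In the chaos kernel of $U-U_\kappa$, at least one momentum exceeds $\kappa$. Since $\sum_{|p|>\kappa}G(p)^2\lesssim\kappa^{-2}$, the preceding argument and Cauchy--Schwarz give $\|U-U_\kappa\|_{L^2}\lesssim\Gamma\kappa^{-1/2}$.

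For a complex Gaussian variable $\phi$ with variance $v$ and any mean,
\[
\Wick{(|\phi|^2-y)^2}=(|\phi|^2-y-2v)^2-2v^2-2yv .
\]
Apply this with $y=w-2d$ and $v=\E|\psi_\kappa(x)|^2\lesssim\log\kappa$. It gives
\[
U_\kappa\ge-2\lambda\int\bigl((v-d)^2+w(v-d)\bigr)\ge-C\Gamma_0\log^2\kappa .
\]
By \eqref{eq:hyper}, $\PP(U<-C\Gamma_0\log^2\kappa-1)\lesssim\exp(-c\kappa^{1/4}\Gamma^{-1/2})$. Summing over dyadic $\kappa\ge C\Gamma^{12}$ proves (iii).
\end{proof}

For a real function $u$, let $U_u(\psi)=\int(\lambda\wick{|\psi|^4}+u\wick{|\psi|^2})$. This is $U-\lambda\int w^2$ with $z=0$ and $w=-u/2\lambda$. Lemma~\ref{lem:nelson} yields
\begin{equation}\label{eq:Uu}
\begin{aligned}
\|U_u(\psi)\|_{L^2}&\lesssim(1+\|u\|_\infty)\bigl(M^{-1/2}+\|SS^*-1\|_{(3)}\bigr),\\
\|U_u(\psi)-U_u(\psi')\|_{L^2}&\lesssim(1+\|u\|_\infty)\dist(S,S'),\\
\log\E e^{-2U_u(\psi)}&\lesssim(1+\lambda^{-1})(1+\|u\|_\infty)^2 .
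\end{aligned}
\end{equation}

\section{Estimates of the gauge field}\label{sec:gauge}

\subsection{Determinants}

Let $\tau_\nu$ be the shift by $\eps e_\nu$. Expanding the links gives
\[
-\Delta_A:=D_A^*D_A=-\Delta+H_1(A)+H_2(A)+H_3(A),
\]
where $\|H_3(A)\|\lesssim\eps\|A\|_\infty^3$ and
\[
H_1(A)=\frac i\eps\sum_\nu(\tau_\nu^*A_\nu-A_\nu\tau_\nu),\qquad H_2(A)=\frac12\sum_\nu(A_\nu^2\tau_\nu+\tau_\nu^*A_\nu^2).
\]
In this section $A$ is divergence-free. Then
\[
H_1(A)f=-i\sum_\nu\bigl(A_\nu D_{0,\nu}f-(\tau_\nu^*A_\nu)D_{0,\nu}^*f\bigr).
\]
Since $H_1(A)$ is self-adjoint, it follows that
\begin{equation}\label{eq:H1}
\|H_1(A)G^{1/2}\|=\|G^{1/2}H_1(A)\|\lesssim\|A\|_\infty .
\end{equation}
For a self-adjoint operator $N$, set
\[
K_1=G^{1/2}H_1(A)G^{1/2},\qquad K_2=G^{1/2}(H_2(A)+N)G^{1/2},\qquad K=K_1+K_2 .
\]
We say that $K$ is \emph{associated with} $(A,N)$. By \eqref{eq:H1},
\begin{equation}\label{eq:K}
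\|K_1\|_{(3)}\lesssim M^{-1/3}\|A\|_\infty,\qquad\|K_2\|_{(3/2)}\lesssim M^{-2/3}(\|A\|_\infty^2+\|N\|).
\end{equation}

\begin{lemma}\label{lem:det}
If $1+K>0$, then
\[
\log\det(1+K)=\Pi(A)+\tr(GN)+\mathcal R(K_1,K_2).
\]
Here $\mathcal R(0,0)=0$, and $\mathcal R$ is Lipschitz for $\|K_1\|_{(3)}+\|K_2\|_{(3/2)}$ on bounded sets on which $1+K\ge c$. The quadratic form is $\Pi(A)=V\sum_q\hat A(q)^*\Pi(q)\hat A(q)$, where
\[
\Pi(q)=\Pi_\infty(q)+O(1/M),\qquad|\nabla\Pi_\infty|\lesssim1/M,\qquad|\Pi_\infty(q)|\lesssim\log(1+|q|/M),
\]
and $\Pi_\infty$ does not depend on $L,T$.
\end{lemma}
\begin{proof}
By parity, $\tr K_1=0$. The identity therefore holds with $\Pi(A)=\tr(GH_2(A))-\frac12\tr K_1^2$ and
\[
\mathcal R=\tr\bigl(\log(1+K)-K+\tfrac12K^2\bigr)-\tr K_1K_2-\tfrac12\tr K_2^2 .
\]
The first term has derivative $\tr(\dot KK^2(1+K)^{-1})$. H\"older's inequality now gives the Lipschitz bound.

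With $s_\nu=\frac2\eps\sin\eps(p_\nu+q_\nu/2)$, we have
\[
\Pi_{\nu\nu'}(q)=\frac1V\sum_p\Bigl(\delta_{\nu\nu'}\cos(\eps p_\nu)G(p)-\frac12s_\nu s_{\nu'}G(p)G(p+q)\Bigr).
\]
Let $\Pi_\infty$ be the corresponding integral. Since $|s_\nu|\le G(p)^{-1/2}+G(p+q)^{-1/2}$, the summand is $O(G(p)+G(p+q))$. Its gradients in $p$ and in $q$ are $O(G(p)^{3/2}+G(p+q)^{3/2})$. This gives the first two bounds.

At $q=0$ the summand is $\frac12\partial_\nu\partial_{\nu'}\log(M^2+\omega(p))$. So $\Pi_\infty(0)=0$ by periodicity. In $\Pi_\infty(q)-\Pi_\infty(0)$, the region $|p|\le2|q|$ contributes $O(\log(1+|q|^2/M^2))$. By the gradient bound, the remaining region contributes $O(|q|/(|q|+M))$.
\end{proof}

\subsection{Removal of the high frequencies}

Fix a smooth, radial, nonincreasing $\chi$ that equals one on $|p|\le1$ and vanishes on $|p|\ge2$. Put $\chi_j=\chi(2^{-j}\cdot)$. Let $B$ be a deterministic divergence-free field with $\|B\|_\infty\le1$; it is zero unless stated otherwise.

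Let $A_j$ be $a+B$ plus a field like $A^\perp$ whose spectral density is multiplied by $\chi_j$. We realize these fields with independent increments $X_j=A_{j+1}-A_j$. The frequencies of $X_j$ lie in $2^j\le|p|\le2^{j+2}$. Put $b_j=g^2\int_{\rm B}\chi_j/(1+\omega)$. For $1\le M\le1/\eps$ and a real function $u$, define
\[
\cZ_j(A)=\det(M^2-\Delta)\int\exp\Bigl(-\|D_A\phi\|^2-M^2\|\phi\|^2-\int\bigl(\lambda\wick{|\phi|^4}+(u-b_j)\wick{|\phi|^2}\bigr)\Bigr)d\phi .
\]
These objects are constant in $j$ once $2^j\ge\sqrt2\pi/\eps$, and we then write $j=\infty$. For constant $u$,
\begin{equation}\label{eq:match}
Z^0\doteq\det(M^2-\Delta)^{-1}\,\E\cZ_\infty(A_\infty)\qquad\text{if}\quad\sigma=M^2+u+4\lambda(c_1-c_M).
\end{equation}
Set $\eta=10^{-3}$ and $R_j=2^j+M$.

\begin{proposition}\label{prop:UV}
There are an absolute constant $p_0$ and numbers $\kappa_j=O(\log R_j)$, depending only on $\eps,M,j$, with the following property. Put
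\[
Y_j=\exp\Bigl(g^2V\sum_{i<j}\kappa_i\Bigr)\E\cZ_j(A_j).
\]
If $R_k\ge C(1+\lambda^{-1}+\|u\|_\infty)^{p_0}$, then
\begin{equation}\label{eq:UV}
|Y_\infty-Y_k|\lesssim R_k^{-\eta/2}Y_k+\exp(-R_k^{\eta/3}).
\end{equation}
For fixed $g,\lambda,M$ and $B=0$, the number $Y_\infty$ is bounded above and away from zero, uniformly in small $\eps$ and in bounded sets of $u$ in $L^\infty$.
\end{proposition}

\begin{proof}
Fix $j\ge k$ with $2^j<\sqrt2\pi/\eps$. Write $R=R_j$, $A=A_j$, $X=X_j$ and $\beta=b_{j+1}-b_j\lesssim1$. Taking $p_0=10/\eta$, we may assume that $R$ is large and that $1+\lambda^{-1}+\|u\|_\infty\le R^{\eta/10}$.

\emph{Step 1: Change of reference mass.} Let $\tilde M^2=M^2+R^{8\eta}$, and use this mass in $G$, $\Pi$ and the Wick ordering. Then $\tilde M\ge R^{4\eta}$, $2^j+\tilde M\asymp R$ and $\eps R\lesssim1$. Put
\[
\tilde u=u-b_j-4\lambda(c_M-c_{\tilde M})-R^{8\eta}=O(R^{8\eta}).
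\]
Let $K$ be associated with $(A,H_3(A))$, and $K'$ with $(A+X,H_3(A+X)-\beta)$. If both have norm at most $\frac12$, then
\begin{equation}\label{eq:rep}
\cZ_j(A)=\frac{\cN\,\E_\xi e^{-U_{\tilde u}(\psi)}}{\det(1+K)},\qquad
\cZ_{j+1}(A+X)=\frac{\cN e^{-\beta c_MV}\,\E_\xi e^{-U_{\tilde u}(\psi')}}{\det(1+K')} .
\end{equation}
Here $S=(1+K)^{-1/2}$, $S'=(1+K')^{-1/2}$, and $\cN$ is the same deterministic constant in both formulas.

\emph{Step 2: The good event.} Put $P_\nu=2A_\nu X_\nu+X_\nu^2-\E X_\nu^2$. Let $\mathcal G_j$ be the event that
\begin{equation}\label{eq:good}
\|A\|_\infty+\|X\|_\infty\le R^\eta,\qquad
\sum_{\nu,q}\frac{|\hat P_\nu(q)|^2}{\tilde M+|q|}\le R^{-1/2},\qquad
|\Pi(A+X)-\Pi(A)-\E\Pi(X)|\le R^{-\eta}.
\end{equation}
We claim that $\PP(\mathcal G_j^c)\lesssim\exp(-R^\eta)$. The first condition is handled by \eqref{eq:sup}, with $v\lesssim\log R$.

Now condition on $A$ with $\|A\|_\infty\le R^\eta$. Since $\E|\hat X(p)|^2\lesssim4^{-j}$,
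\[
\E|\hat P_\nu(q)|^2\lesssim4^{-j}\sum_{|p|\le2^{j+2}}\bigl(|\hat A(q-p)|^2+\E|\hat X(q-p)|^2\bigr).
\]
Moreover, $4^{-j}\sum_{|p|\le2^{j+2}}(\tilde M+|p+p'|)^{-1}\lesssim1/R$ for every $p'$. So the sum in \eqref{eq:good} has mean $O(R^{2\eta-1})$.

Lemma~\ref{lem:det} gives $|\Pi(q)|\lesssim|q|/\tilde M$ for $|q|\ge1$. The third quantity in \eqref{eq:good} therefore has $L^2$ norm at most $C(1+\|A\|)/\tilde M\lesssim R^{-3\eta}$. Applying \eqref{eq:hyper} with $n=2$ to both quantities proves the claim.

\emph{Step 3: Comparison of the operators.} Work on $\mathcal G_j$. By \eqref{eq:K}, $\|K_1\|_{(3)}+\|K_2\|_{(3/2)}\lesssim R^{-\eta/3}$. We show that
\begin{equation}\label{eq:KK}
\|K_1'-K_1\|_{(3)}+\|K_2'-K_2\|_{(3/2)}\lesssim R^{-1/4}.
\end{equation}
Let $\mathsf Q$ project onto $|p|\ge2^{j-1}$. The frequency support of $X$ gives $(1-\mathsf Q)H_1(X)(1-\mathsf Q)=0$. By \eqref{eq:H1},
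\[
\|K_1'-K_1\|_{(3)}\lesssim\|X\|_\infty\|G^{1/2}\mathsf Q\|_{(3)}\lesssim R^{\eta-1/3}.
\]
Next, $G^{-1/2}(K_2'-K_2)G^{-1/2}$ equals
\[
\frac12\sum_\nu(P_\nu\tau_\nu+\tau_\nu^*P_\nu)+\sum_\nu\E X_\nu^2\Bigl(\frac{\tau_\nu+\tau_\nu^*}2-1\Bigr)+(\E|X|^2-\beta)+\bigl(H_3(A+X)-H_3(A)\bigr).
\]
The last three terms contribute $O(\eps^{2/3})$, $O(2^{-j}\tilde M^{-2/3})$ and $O(\eps R^{3\eta})$, respectively. Each of these is $O(R^{-2/3})$. For the first term,
\[
\|G^{1/2}P_\nu G^{1/2}\|_{(3/2)}^2\le\|G^{1/8}\|_{(12)}^4\|G^{3/8}P_\nu G^{3/8}\|_{(2)}^2\lesssim\sum_q\frac{|\hat P_\nu(q)|^2}{\tilde M+|q|},
\]
because $\sum_pG(p)^{3/4}G(p+q)^{3/4}\lesssim(\tilde M+|q|)^{-1}$. This proves \eqref{eq:KK}.

\emph{Step 4: Comparison of the partition functions.} Let $\Pi^\perp_\infty$ be the transverse component of $\Pi_\infty$. Lemma~\ref{lem:det} and the Riemann sum estimate give
\[
\E\Pi(X)=g^2Vv_j+O(1/\tilde M),\qquad v_j=\int_{\rm B}\frac{\chi_{j+1}-\chi_j}{\omega}\,\Pi_\infty^\perp=O(\log R).
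\]
On $\mathcal G_j$, the $H_3$ terms contribute $O(\eps\log(2/\eps)R^{3\eta})$ to the trace. Hence
\[
\log\frac{\det(1+K')}{\det(1+K)}=V(g^2v_j-\beta c_{\tilde M})+O(R^{-\eta}).
\]
We define $\kappa_j=v_j+g^{-2}\beta(c_M-c_{\tilde M})$, and $\kappa_j=0$ once $X_j=0$.

By \eqref{eq:Uu} and \eqref{eq:KK}, $U_{\tilde u}(\psi)-U_{\tilde u}(\psi')$ has $L^2$ norm $O(R^{8\eta-1/4})$. By \eqref{eq:hyper}, its modulus exceeds $R^{-\eta}$ with probability $O(\exp(-R^{1/10}))$. For both fields, \eqref{eq:Uu} and Jensen's inequality give
\[
\E_\xi e^{-2U_{\tilde u}}\le\exp(CR^{17\eta}),\qquad\E_\xi e^{-U_{\tilde u}}\ge\exp(-CR^{8\eta}).
\]
By Cauchy--Schwarz, the two expectations in \eqref{eq:rep} have ratio $1+O(R^{-\eta})$. Thus, on $\mathcal G_j$,
\begin{equation}\label{eq:step}
e^{g^2V\kappa_j}\cZ_{j+1}(A_{j+1})=(1+O(R^{-\eta}))\,\cZ_j(A_j).
\end{equation}

\emph{Step 5: Conclusion.} Off $\mathcal G_j$ we use the diamagnetic inequality and \eqref{eq:Uu}, with the original mass $M$. They bound both $\cZ_j(A_j)$ and $\cZ_{j+1}(A_{j+1})$ by
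\[
\exp\bigl(C(1+\lambda^{-1})(1+\|u\|_\infty+j)^2\bigr)\le\exp(R^\eta/4).
\]
Since $\sum_{i\le j}|\kappa_i|\lesssim\log^2R$, we obtain
\[
|Y_{j+1}-Y_j|\lesssim R_j^{-\eta}Y_j+\exp(-R_j^\eta/2).
\]
Iterating proves \eqref{eq:UV}.

For the last assertion, fix a large $k$. The upper bound follows from \eqref{eq:UV} and the bound just obtained for $\cZ_k$. With probability at least $\frac12$, all the events $\mathcal G_j$, $j\ge k$, occur. On this event, \eqref{eq:step} reduces the lower bound to one for $\cZ_k(A_k)$.

In \eqref{eq:rep} with $j=k$, the determinant and the expectation are bounded above and below uniformly in $\eps$. The same holds for $\cN$, since up to such bounded factors it equals $\prod_p(1-R^{8\eta}G(p))e^{R^{8\eta}G(p)}$.
\end{proof}

\section{Partition functions on a fixed torus}\label{sec:asym}

\subsection{The Higgs regime}

Fix $g_0,\lambda_0>0$, on which constants may now depend. Let $\hbar\to0$ with
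\begin{equation}\label{eq:semi}
g^2=\hbar g_0^2,\qquad\lambda=\hbar\lambda_0,\qquad\sigma=-1+O(\hbar l),\qquad l=\log(1/\hbar).
\end{equation}
Take $M=1$, $u=\sigma-1$, $2^k\asymp\hbar^{-p_0-1}$ and $\eps\le2^{-k}$. Put
\[
v^2=\frac{b_k-\sigma}{2\lambda}\asymp\hbar^{-1},\qquad m_H^2=4\lambda v^2\to2,\qquad m_A^2=2g^2v^2\to g_0^2/\lambda_0 .
\]
These numbers do not depend on $L,T$.

\begin{proposition}\label{prop:higgs}
As $\hbar\to0$, uniformly in $\theta,\eps,L,T$,
\begin{equation}\label{eq:higgsZ}
Z(L,T)\doteq(1+o(1))\det(m_H^2-\Delta)^{-1/2}\det(m_A^2-\Delta)^{-1/2}.
\end{equation}
For real trigonometric polynomials $f$ of bounded degree and bounded norm,
\begin{equation}\label{eq:char}
\mu_{L,T}(e^{iE(f)})=\exp\bigl(-\tfrac12\langle f,m_A^2(m_A^2-\Delta)^{-1}f\rangle\bigr)+o(1).
\end{equation}
\end{proposition}

\begin{proof}
We identify $f$ with its plaquette averages. Let $B$ be the mean-zero, divergence-free field with $dB=g(f-\bar f)$. Then $\|B\|_\infty\lesssim\hbar^{1/2}$. For \eqref{eq:higgsZ} we take $f=0$. We write $O(\hbar^\infty)$ for terms smaller than every power of $\hbar$.

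\emph{Step 1: The constant mode.} Write $\phi=e^{i\vartheta}(z+\psi)$, with $z\ge0$ and $\psi$ of spatial mean zero. Let $P_0$ project onto constants, and let $Q_A$ be the compression of $-\Delta_A$ to mean-zero functions. Then
\begin{equation}\label{eq:zero}
\cZ_k(A)=\cN\,\frac{\det Q_0}{\det Q_A}\,V\int_0^\infty e^{-z^2\|D_A1\|^2}\,\E_\xi\bigl[e^{2z\re\langle\Delta_A1,\psi\rangle-U}\bigr]\,d(z^2).
\end{equation}
Here $\psi$ has covariance $Q_A^{-1}$, $U$ is given by \eqref{eq:U} with $w=v^2$, and now
\[
\cN=e^{V(\lambda v^4-c_1)}\frac{\det(1-\Delta)}{\det Q_0}\gtrsim1 .
\]

Put $\alpha=\hbar^{1/2}l^2$. By \eqref{eq:sup}, $\PP(\|A_k-a\|_\infty>\alpha)=O(\hbar^\infty)$. In Steps 1--3 we consider values $A$ of $A_k$ with $\|A-a\|_\infty\le\alpha$, as well as $A=0$.

The range of $a$ ensures that $\omega(p+a)\ge c(1+\omega(p))$ for $p\ne0$. Since $\|D_A-D_a\|\lesssim\alpha$, it follows that $Q_A\ge c(1-\Delta)$.

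Because $A$ is divergence-free,
\[
-\Delta_A1(x)=\sum_\nu\bigl(\mathsf r(A_\nu(x))+\mathsf r(-A_\nu(x-\eps e_\nu))\bigr),\qquad\mathsf r(y)=\eps^{-2}(1+i\eps y-e^{i\eps y}).
\]
As $|\mathsf r'(y)|\le|y|$ and $\Delta_a1$ is constant, we get
\begin{equation}\label{eq:lin}
\|\Delta_A1\|\lesssim\|A\|_\infty^2,\qquad\|(1-P_0)\Delta_A1\|\lesssim\alpha\|A\|.
\end{equation}
Write $Q_A+P_0=G^{-1/2}(1+K)G^{-1/2}$. Then $K$ is associated with $(A,H_3(A)+P_0-1+N_A)$, where $N_A$ has rank at most two and norm $O(\|A\|_\infty^2)$. Lemma~\ref{lem:det} gives
\[
\Bigl|\log\frac{\det Q_A}{\det Q_0}\Bigr|\lesssim|\Pi(A)|+\|A\|_\infty\lesssim|a|+\alpha .
\]
Moreover, $\psi=G^{1/2}S_A\xi$ with $S_A=(1-P_0)(1+K)^{-1/2}$. These operators satisfy the assumptions of Section~\ref{sec:higgs}, and $\dist(S_A,S_0)\lesssim\|A\|_\infty$.

\emph{Step 2: Large values.} Put $s=\sqrt\lambda(z^2-v^2)$. In Lemma~\ref{lem:nelson} we have $\Gamma_0\lesssim1$ and $\Gamma\lesssim(1+|s|)^{3/2}$. Hence
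\[
\|U-Vs^2\|_{L^2}\lesssim(1+|s|)^{3/2},\qquad\log\E_\xi e^{-4U}\lesssim\log^2(2+|s|).
\]
By \eqref{eq:hyper}, $\PP(U\le Vs^2/2)\lesssim\exp(-c|s|^{1/4})$. Cauchy--Schwarz then gives
\begin{equation}\label{eq:dom}
\E_\xi e^{-2U}\lesssim\exp(-c|s|^{1/4}).
\end{equation}
By \eqref{eq:lin}, $\E_\xi e^{4z\re\langle\Delta_A1,\psi\rangle}\le\exp(Cz^2\alpha^2\|A\|^2)$. Also $\|D_A1\|^2\ge c\|A\|^2$. The integrand in \eqref{eq:zero} is therefore at most
\[
C\exp(-cz^2\|A\|^2-c|s|^{1/4}).
\]

This has three consequences. First, $\cZ_k(0)\lesssim\cN\lambda^{-1/2}$. By the diamagnetic inequality, the event $\|A_k-a\|_\infty>\alpha$ thus contributes $\cN\,O(\hbar^\infty)$ to $\E\cZ_k(A_k)$. Second, the region $|s|>\hbar^{-1/10}$ contributes $\cN\,O(\hbar^\infty)$. Third, so does the event $|a|>\alpha$, since $z^2\|A\|^2\gtrsim l^4$ on it when $|s|\le\hbar^{-1/10}$.

\emph{Step 3: The main term.} Let $\|A\|_\infty\le2\alpha$ and $|s|\le\hbar^{-1/10}$. Then $z^2\|D_A1\|^2=v^2\|A\|^2+o(1)$ and $z\|\Delta_A1\|=o(1)$. Put $\psi_0=G^{1/2}S_0\xi$. We use \eqref{eq:U}, $\int\psi=0$ and Lemma~\ref{lem:nelson}(i)--(ii). They give, uniformly for bounded $s$,
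\[
U-Vs^2-m_H^2\int\bigl((\re\psi_0)^2-\tfrac12c_1\bigr)\longrightarrow0\quad\text{in }L^2 .
\]
The bound \eqref{eq:dom} provides uniform integrability and a dominating function of $s$. Since $d(z^2)=\lambda^{-1/2}ds$,
\[
\cZ_k(A)=\cN\sqrt{\pi V/\lambda}\;\Xi\,\Bigl((1+o(1))e^{-v^2\|A\|^2}+O(\hbar^\infty)\Bigr),
\]
where
\[
\Xi=e^{m_H^2c_1V/2}\prod_{p\ne0}\Bigl(1+\frac{m_H^2}{\omega}\Bigr)^{-1/2}\asymp1 .
\]

\emph{Step 4: The gauge integral.} Integrating over $a$ and the Gaussian modes gives
\begin{equation}\label{eq:gaugeint}
\E e^{-v^2\|A_k\|^2}=\frac{1+o(1)}{4\pi v^2}\prod_{p\ne0}\Bigl(1+\frac{m_A^2\chi_k}{\omega}\Bigr)^{-1/2}
\exp\Bigl(-\frac V2\sum_{p\ne0}\frac{m_A^2|\hat f(p)|^2}{m_A^2+\omega(p)}\Bigr).
\end{equation}
This is at least a fixed power of $\hbar$. So all the $O(\hbar^\infty)$ terms are negligible. As $g^2\sum_{i<k}|\kappa_i|\to0$, the additive error in \eqref{eq:UV} is negligible as well, and $Y_\infty=(1+o(1))Y_k$. By the Riemann sum estimate, replacing $\chi_k$ with $1$ in \eqref{eq:gaugeint} changes the logarithm by $\mathsf cV+O(2^{-k})$.

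Since $g^2V\to0$, \eqref{eq:Z} and \eqref{eq:theta} give $Z=(1+o(1))\sqrt{2\pi/(g^2V)}\,Z^0$, uniformly in $\theta$. For $f=0$, we conclude from \eqref{eq:match} that
\[
Z\doteq(1+o(1))\sqrt{\frac{2\pi}{g^2V}}\,\sqrt{\frac{\pi V}{\lambda}}\,\frac1{4\pi v^2}\prod_{p\ne0}(\omega+m_H^2)^{-1/2}(\omega+m_A^2)^{-1/2}.
\]
The three prefactors multiply to $(m_Hm_A)^{-1}$, which is the missing factor at $p=0$. This proves \eqref{eq:higgsZ}.

Finally, insert $e^{iE(f)}$ in \eqref{eq:Z}. The mean-zero part of $f$ gives $e^{iJ(B)}$, which shifts $A$ by $B$. By Poisson summation, the sum over the constant mode of $h$ becomes $\sqrt{2\pi/(g^2V)}\,(e^{-V\bar f^2/2}+o(1))$. Formula \eqref{eq:char} now follows from \eqref{eq:gaugeint}.
\end{proof}

\subsection{The heavy scalar}

Fix $g,\lambda$, on which constants may now depend, and take $u=0$. Define $M$ by $\sigma=M^2+4\lambda(c_1-c_M)$, and let $\eps\le\sigma^{-1/2}$. Since $0\le c_1-c_M\lesssim\log M$, we have $M\to\infty$ as $\sigma\to\infty$, uniformly in $\eps$.

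\begin{proposition}\label{prop:heavy}
As $\sigma\to\infty$, the following hold uniformly in $\theta,\eps,L,T$.
\begin{enumerate}
\item[(i)] $Z(L,T)\doteq(1+o(1))\det(M^2-\Delta)^{-1}\,\Theta_V(t)$.
\item[(ii)] Let $n$ be the integer nearest to $\bar h$. For every $\delta>0$,
\[
\sup_{\|f\|\le1}\mu_{L,T}(|\langle f,h-n\rangle|>\delta)\to0 .
\]
\item[(iii)] If $\theta=\pi$ and $T\in4\eps\mathbb N$, then $Z_\sC(L,T)/Z(L,T)\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Comparison with the free field.} The field $A_0$ has frequencies at most two. For bounded $A_0$, write
\[
\cZ_0(A_0)=\det(1+K)^{-1}\,\E_\xi e^{-U_{-b_0}(\psi)},
\]
with $K$ associated with $(A_0,H_3(A_0))$. Both factors tend to one, by \eqref{eq:K}, Lemma~\ref{lem:det} and \eqref{eq:Uu}. The diamagnetic inequality bounds $\cZ_0(A_0)$ uniformly. So $Y_0\to1$, and Proposition~\ref{prop:UV} with $k=0$ gives
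\begin{equation}\label{eq:heavyZ}
\E\cZ_\infty(A_\infty)=(1+o(1))\exp\Bigl(-g^2V\sum_j\kappa_j\Bigr).
\end{equation}

Let $\PP_M$ be the joint law of $(r,J)$ that \eqref{eq:currents} defines for the free potential $M^2|\phi|^2$. The left-hand side of \eqref{eq:heavyZ} is $\E_M\mathcal D$, where
\[
\mathcal D=\mathbf 1_{\{\text{zero winding}\}}\exp\Bigl(-\frac{g^2}2\|h-\bar h\|^2-\int\bigl(\lambda\wick{r^4}-g^2c_1\wick{r^2}\bigr)\Bigr).
\]
The square $\mathcal D^2$ is the same density with $g^2$ and $\lambda$ doubled and $M$ unchanged. The numbers $\kappa_j$ do not depend on the couplings. So \eqref{eq:heavyZ} gives $\E_M\mathcal D^2/(\E_M\mathcal D)^2\to1$, that is,
\begin{equation}\label{eq:L2}
\mathcal D/\E_M\mathcal D\to1\quad\text{in }L^2(\PP_M).
\end{equation}
In particular, the winding vanishes with $\PP_M$-probability tending to one.

\emph{Step 2: The free current.} For every link field $B$,
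\begin{equation}\label{eq:cf}
\E_Me^{iJ(B)}=\det(M^2-\Delta)/\det(M^2-\Delta_B).
\end{equation}
Let $B$ be mean-zero and divergence-free, with $dB=f-\bar f$. Expanding \eqref{eq:cf} to second order and using Lemma~\ref{lem:det} gives
\[
\E_MJ(B)^2=2\Pi(B)\lesssim\|f\|^2/M .
\]
Thus $\langle f,h-\bar h\rangle\to0$ in probability.

Next, let $B$ be a link field whose plaquette holonomies all equal $e^{2\pi i\eps^2/V}$. For zero winding, $e^{iJ(B)}=e^{2\pi i\bar h}$. The logarithm of \eqref{eq:cf} is
\[
-\int_0^\infty e^{-M^2\tau}\tr(e^{\tau\Delta}-e^{\tau\Delta_B})\frac{d\tau}\tau .
\]
By the Feynman--Kac formula, the trace is the sum over starting points of the expectation of $1-\cos(\text{holonomy angle})$ over closed random walks of duration $\tau$.

Lift the walk to a walk $\mathsf X$ on $\eps\mathbb Z^2$ starting from zero, and put $\mathcal A_\tau=\int_0^\tau\mathsf X^1d\mathsf X^2$. For a contractible loop the angle is $2\pi\mathcal A_\tau/V$. For a noncontractible loop, one of its two halves has displacement at least $\frac12$.

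We split the loop at time $\tau/2$ and use time reversal, as in the midpoint argument of \cite{He26}. The transition probabilities on $\Lambda$ at time $\tau/2$ are at most $C\min\{1,\eps^2(1+\tau^{-1})\}$. The process $\mathcal A$ is a martingale with $\E\mathcal A_\tau^2\lesssim\tau^2$, and $\E|\mathsf X_\tau|^4\lesssim\tau^2+\eps^2\tau$. Hence
\[
0\le\tr(e^{\tau\Delta}-e^{\tau\Delta_B})\lesssim\min\{\eps^{-2},1+\tau^{-1}\}\,\E\bigl(\mathcal A_{\tau/2}^2+|\mathsf X_{\tau/2}|^4\bigr)\lesssim\tau+\tau^2 .
\]
So \eqref{eq:cf} tends to one, and $\dist(\bar h,\mathbb Z)\to0$ in probability.

The function $\Theta_V$ is positive, continuous and periodic. Parts (i) and (ii) now follow from \eqref{eq:Z}, \eqref{eq:match}, \eqref{eq:heavyZ} and \eqref{eq:L2}.

\emph{Step 3: The twisted partition function.} Write $\sK=e^{-T\sH_L/4}=\sK_++\sK_-$. Here $\sK_\pm$ inserts the indicator that the mean of $h-\frac12$ over the slab has sign $\pm$, with weight $\frac12$ for a tie. These operators are self-adjoint, have nonnegative kernels, and satisfy $\sC\sK_+=\sK_-\sC$.

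Expand $Z_\sC=\tr(\sC\sK^4)$ in the four signs. Either two consecutive signs differ, or all four agree. In the second case we use
\[
\tr(\sC\sK_\pm^4)\le\tr(\sC\sK_\mp\sK_\pm\sK^2).
\]
Cauchy--Schwarz therefore gives $Z_\sC\le8\|\sK_+\sK_-\|_{(2)}\|\sK^2\|_{(2)}$. We have $\|\sK^2\|_{(2)}^2=Z$. Also, $\|\sK_+\sK_-\|_{(2)}^2=\tr(\sK_-\sK_+\sK_+\sK_-)$ is at most $Z$ times the probability that two adjacent slabs have different signs or a tie. By (ii), this probability tends to zero.
\end{proof}

\section{From one torus to the plane}\label{sec:double}

In this section all constants are absolute. Let $\nn\in\{1,2\}$, with $\theta=\pi$ if $\nn=2$. Put
\[
\sfs(L,T)=\log\frac{Z(L,T)^2}{\nn\,Z(L,2T)},\qquad
\sfb(L,T)=\begin{cases}0,&\nn=1,\\ Z_\sC(L,T)/Z(L,T),&\nn=2,\end{cases}
\]
and
\[
\zeta(\ell)=\max_{L,T\in\{\ell,2\ell\}}\bigl(|\sfs(L,T)|+\sfb(L,T)\bigr).
\]
The quantity $\sfs$ is unchanged when $Z$ is multiplied by $e^{\mathsf cV}$. We write $\ell_j=2^j\ell$, and $F_\tau$ for the time translate of $F$.

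\begin{proposition}\label{prop:double}
There is a constant $C_*$ with the following property. Suppose that $\gamma\ell\ge C_*$ and $C_*\zeta(\ell)\le e^{-\gamma\ell}$. Then $\mu_{\ell_j,\ell_j}$ converges locally to a measure $\mu$. For $F$ supported in a square of side $\ell_j$,
\begin{equation}\label{eq:TV}
|\mu(F)-\mu_{2\ell_j,2\ell_j}(F)|\lesssim e^{-\gamma\ell_j}\|F\|_\infty .
\end{equation}
If $\nn=1$, then $\mu$ is a vacuum with gap $\gamma$.

If $\nn=2$, suppose also that $\ell\ge8$ is a power of two and that $\mu_{2\ell,2\ell}(\cO\cO_{\ell/4})\ge\frac34$. Then $\mu=\frac12(\mu^++\mu^-)$, where $\mu^\pm$ are vacua with gap $\gamma$, are exchanged by $\sC$, and satisfy $\pm\mu^\pm(\cO)\ge\frac12$.
\end{proposition}

\begin{proof}
\emph{Step 1: The spectrum.} Subtract a constant from $\sH_L$ so that its eigenvalues are $0=\mathcal E_0\le\mathcal E_1\le\cdots$. Let $\Omega_i$ be the eigenvectors. We claim that, if $|\sfs|+\sfb\le\zeta$ at $(L,T)$ and $\zeta$ is small, then
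\begin{equation}\label{eq:spec}
\sum_{i\ge\nn}e^{-T\mathcal E_i}\lesssim\zeta,\qquad T\mathcal E_{\nn-1}\lesssim\zeta,
\end{equation}
and that for $\nn=2$ the vectors $\Omega_0,\Omega_1$ have opposite $\sC$-parity.

For $\nn=1$ this follows from $\sum e^{-2T\mathcal E_i}\le\sum e^{-T\mathcal E_i}$. For $\nn=2$, the traces of $e^{-T\sH_L}$ on the two parity sectors are $z_\pm=\frac12Z(1\pm\sfb)$. The traces $y_\pm$ of its square satisfy $y_\pm\le z_\pm^2$ and $y_++y_-=\frac12Z^2e^{-\sfs}$. Hence $y_\pm\ge(1-C\zeta)z_\pm^2$. The top eigenvalue in each sector is at least $y_\pm/z_\pm\ge(1-C\zeta)z_\pm$, which proves the claim.

It follows that, for $T'\in\{2T,4T\}$,
\begin{equation}\label{eq:time}
|\sfs(L,T')|\lesssim\zeta^2,\qquad\sfb(L,T')\lesssim\zeta .
\end{equation}
Indeed, the sum in \eqref{eq:spec} is at least squared. For $\nn=2$, the splitting $x=e^{-T'\mathcal E_1}=1-O(\zeta)$ enters $\sfs$ only through $(1+x)^2/(2+2x^2)=1+O(\zeta^2)$.

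\emph{Step 2: Doubling.} The symmetry \eqref{eq:trace} and the inequality \eqref{eq:twist} give
\begin{align}
\sfs(2L,T)&=2\sfs(L,T)-2\sfs(T,L)+\sfs(2T,L),\label{eq:id}\\
\sfb(2L,T)&\le2e^{\sfs(T,L)}\,\sfb(L,T)^2 .\label{eq:bb}
\end{align}
Let $\zeta=\zeta(\ell)$ be small. Taking $(L,T)=(2\ell,\ell)$ gives $|\sfs(4\ell,\ell)|\le5\zeta$ and $\sfb(4\ell,\ell)\lesssim\zeta^2$. So \eqref{eq:spec} and \eqref{eq:time} hold with $T=\ell$ for each $L\in\{\ell,2\ell,4\ell\}$.

In particular, $|\sfs(L,T)|\lesssim\zeta^2$ for $L,T\in\{2\ell,4\ell\}$. Applying \eqref{eq:bb} with $L\in\{\ell,2\ell\}$ and $T\in\{2\ell,4\ell\}$ gives the same bound for $\sfb$. Thus $\zeta(2\ell)\le C_*\zeta(\ell)^2$ if $C_*$ is large. By induction,
\[
C_*\zeta(\ell_j)\le\zeta_j:=e^{-\gamma\ell_j}.
\]

\emph{Step 3: Convergence.} Let $L,T\in\{2\ell_j,4\ell_j\}$. Let $F$ be supported in a slab of width $\tau\le\ell_j$, with $\|F\|_\infty\le1$. Put $F_{ii}=\langle\Omega_i,\hat F\Omega_i\rangle$. By \eqref{eq:spec} at $(L,\ell_j)$,
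\[
\mu_{L,T}(F)=\nn^{-1}\sum_{i<\nn}F_{ii}+O(\zeta_j).
\]
For $\nn=2$, positivity of the kernels gives $|\tr(\sC\hat Fe^{-(T-\tau)\sH_L})|\le\tr(\sC e^{-T\sH_L})\lesssim\zeta_j$. So $|F_{00}-F_{11}|\lesssim\zeta_j$. In both cases,
\begin{equation}\label{eq:ground}
\mu_{L,T}(F)=F_{00}+O(\zeta_j).
\end{equation}
The main term does not depend on $T$. Applying this in both coordinate directions gives
\begin{equation}\label{eq:cauchy}
|\mu_{2\ell_j,2\ell_j}(F)-\mu_{4\ell_j,4\ell_j}(F)|\lesssim\zeta_j
\end{equation}
for $F$ supported in a square of side $\ell_j$. This proves convergence and \eqref{eq:TV}. The limit inherits the lattice symmetries and reflection positivity, as well as $\sC$-invariance when $\theta=\pi$.

\emph{Step 4: Ergodic components.} Let $L=2\ell_j$, and let $\mathsf P$ project onto the first $\nn$ eigenvectors. By \eqref{eq:spec}, for fixed $\tau$ and $j\to\infty$,
\[
\|e^{-\tau\sH_L}-\mathsf P\|\le e^{-\gamma\tau}+o(1).
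\]
Let $F,F',F''$ be local, bounded by one, and supported in consecutive slabs with gaps $\tau,\tau'$. By \eqref{eq:ground},
\begin{equation}\label{eq:three}
\bigl|\mu(FF'F'')-\langle\Omega_0,\hat F\,\mathsf P\,\hat F'\,\mathsf P\,\hat F''\Omega_0\rangle\bigr|\le e^{-\gamma\tau}+e^{-\gamma\tau'}+o(1).
\end{equation}
The subtracted term does not depend on the gaps.

The same estimate with two factors shows that $\lim_{\tau\to\infty}\mu(FF'_\tau)$ exists and is a bilinear form of rank at most $\nn$. By the mean ergodic theorem this form is $\mu(F^\circ F'^\circ)$, where $F^\circ$ is the conditional expectation given the events invariant under the time shift. Hence $\mu$ has at most $\nn$ ergodic components.

\emph{Step 5: Long-range order.} Let $\nn=2$ and $q_j=\mu_{2\ell_j,2\ell_j}(\cO\cO_{\ell_j/4})$. By \eqref{eq:cauchy},
\[
q_j=\mu_{4\ell_j,4\ell_j}(\cO\cO_{\ell_j/4})+O(\zeta_j).
\]
For separations $\ell_j/4$ and $\ell_j/2$, the gap between the two slabs is at least $\ell_j/8$. By \eqref{eq:spec} and \eqref{eq:ground} with $L=4\ell_j$, both correlations equal $\langle\Omega_0,\hat\cO\,\mathsf P\,\hat\cO\Omega_0\rangle+O(\zeta_j^{1/8})$. Thus $|q_{j+1}-q_j|\lesssim\zeta_j^{1/8}$.

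Since $\gamma\ell\ge C_*$ is large, \eqref{eq:TV} gives $\mu((\cO^\circ)^2)=\lim q_j\ge\frac12$. As $\cO^\circ$ is odd under $\sC$, there are exactly two components $\mu^\pm$, and $\sC$ exchanges them. On these components $\cO^\circ=\pm\mathfrak m$, with $\mathfrak m\ge\frac12$.

Spatial translations permute the two components, so translations by $2\eps$ fix them. Time reflection fixes $\cO$, and hence fixes each component. The indicators of the components are $L^2$ limits of functions of the future. Therefore $\mu^\pm$ are reflection positive.

\emph{Step 6: The gap.} Let $\mu^\star$ be an ergodic component. Its density with respect to $\mu$ is $(F'')^\circ$, where $F''=1$ or $F''=1\pm\cO/\mathfrak m$. In particular $\|F''\|_\infty\le3$. Average \eqref{eq:three} over distant translates of $F''$. For all $\tau''\ge0$, this gives
\[
|\mu^\star(FF')-\mu^\star(FF'_{\tau''})|\le6e^{-\gamma\tau}.
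\]
Averaging over $\tau''$ and using ergodicity proves \eqref{eq:gap}.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Put $\hbar=1/|\sigma|$ and multiply all lengths by $\hbar^{-1/2}$. The measure \eqref{eq:measure} is unchanged if the couplings are replaced with $\hbar g^2$, $\hbar\lambda$ and
\[
\hbar\bigl(\sigma-(4\lambda+g^2)(c_1-c_{\hbar^{-1/2}})\bigr)=-1+O(\hbar\log(1/\hbar)).
\]
This is the regime \eqref{eq:semi}. Let $m_*=\min\{\sqrt2,g/\sqrt\lambda\}$ and $\nn=1$. Fix $\ell_*\ge2$. Proposition~\ref{prop:higgs} and Lemma~\ref{lem:free} give, uniformly for $\ell\in[\ell_*,2\ell_*]$,
\[
\zeta(\ell)\le C\ell\,e^{-(\ell-1)(1-\delta/2)m_*}+o(1)\qquad(\hbar\to0),
\]
where $C$ is independent of $\ell_*$. Choose first $\ell_*$ large and then $\hbar$ small. Proposition~\ref{prop:double} then applies with $\gamma=(1-\delta)m_*$. We take the $\ell\in[\ell_*,2\ell_*)$ that is a power of two in the original units. Returning to those units proves (i).

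(ii), (iii) Take $\nn=2$ if $\theta=\pi$, and $\nn=1$ otherwise. Then $\nn$ is the number of integers nearest to $t$, so
\[
\log\frac{\Theta_V(t)^2}{\nn\,\Theta_{2V}(t)}=O(e^{-c(g,\theta)V})\qquad(V\to\infty).
\]
Proposition~\ref{prop:heavy}(i), (iii) and Lemma~\ref{lem:free} give $\zeta(\ell)\le Ce^{-c\ell^2}+o(1)$ as $\sigma\to\infty$, with $C,c$ independent of $\ell$. For $\theta=\pi$, Proposition~\ref{prop:heavy}(ii) shows that $\cO$ and $\cO_{\ell/4}$ are both close to the sign of $n-\frac12$ with high probability. So $\mu_{2\ell,2\ell}(\cO\cO_{\ell/4})\to1$. Given $\gamma$, choose a large power of two $\ell$ and then a large $\sigma$, and apply Proposition~\ref{prop:double}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
First fix a torus, and put $C_V=\max\Theta_V/\min\Theta_V$. Completing the square shows that $Z\,\mu_{L,T}(e^{E(f)})$ is at most $e^{\|f\|^2/2}$ times the partition function with a plaquette-dependent angle. By \eqref{eq:villain}, that partition function is at most its value at angle zero. Hence, by \eqref{eq:Z},
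\begin{equation}\label{eq:Emom}
\mu_{L,T}(e^{E(f)})\le C_Ve^{\|f\|^2/2}.
\end{equation}
Now take $M=1$ and $u=\sigma-1$. By \eqref{eq:Z} and the last assertion of Proposition~\ref{prop:UV}, for $\|f\|_\infty\le1$,
\[
\mu_{L,T}(e^{\varrho(f)})\le C_V\,Y_\infty(u-f)/Y_\infty(u)\le C
\]
uniformly in small $\eps$. The Fourier coefficients of $E$ and $\varrho$ thus have uniformly bounded second moments. So the fields are bounded in mean square in $H^{-3/2}$, and tight in $H^{-2}$.

The constants $\gamma$ and $\ell$ in \eqref{eq:TV} do not depend on $\eps$. On any bounded region, $\mu^\eps$ is therefore arbitrarily close in total variation to the measure on a fixed large torus, uniformly in $\eps$. This gives tightness in $H^{-2}_{\rm loc}$. Tightness of $\mu^{\eps,\pm}$ follows from $\mu^{\eps,\pm}\le2\mu^\eps$.

Reflection positivity, invariance under dyadic translations and \eqref{eq:gap} pass to the limit for bounded continuous functions of finitely many smeared fields. They extend to all translations and all bounded local functions by continuity and approximation. Since $\cO$ is bounded and continuous, the inequalities $\pm\mu^{\eps,\pm}(\cO)\ge\frac12$ also pass to the limit.

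For the last assertion, work in the units of \eqref{eq:semi} and let $f\in C_c^\infty(\mathbb R^2)$. By \eqref{eq:TV}, we may compute the expectation of $e^{iE(f)}$ on the torus of side $2\ell_j$, with an error $O(e^{-\gamma\ell_j})$ that is uniform in small $\hbar$. On this torus $C_V\to1$ as $\hbar\to0$. So \eqref{eq:Emom} allows us to approximate $f$ in $L^2$ by trigonometric polynomials. Apply \eqref{eq:char}, let $\hbar\to0$, and then let $j\to\infty$.
\end{proof}

\end{document}
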